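# The Stefan problem on an evolving surface is classical at almost every time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask when the weak solution of the Stefan problem on an evolving hypersurface is a classical solution. For one phase, under a sign condition that stops the liquid from becoming mushy, we prove that it is classical outside a closed set of times of Hausdorff and packing dimension zero. This holds in every dimension and for data of any size. The motion of the surface destroys the usual reduction to an obstacle problem, so we first develop a regularity theory for an obstacle problem with memory. Collisions of fronts are then treated by continuing each front separately, and all other singularities by an expansion along sequences of singular points. Examples show that neither the sign condition nor the restriction to one phase can be dropped.

## 1 Introduction

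The enthalpy method solves the Stefan problem for all time, but it says nothing about the interface between the phases. Recovering that interface is the central regularity question of the theory. This paper answers it for melting on a moving hypersurface.

Let $\Omega(t)\subset\mathbb R^{n+1}$, $n\ge2$, $0\le t\le T$, be a smooth closed hypersurface carried by a smooth velocity field $\mathbf v$. We consider
$$
\partial^\bullet e-\Delta_\Omega u+e\,\nabla_\Omega\!\cdot\mathbf v=f,\qquad e\in\mathcal E(u),\qquad e(0)=e_0, \tag{1}
$$
where $\partial^\bullet$ is the material derivative, $\mathcal E(u)=u$ for $u<0$, $\mathcal E(0)=[0,1]$ and $\mathcal E(u)=u+1$ for $u>0$. Alphonse and Elliott [AE] proved that (1) is well posed. Their passage to a free boundary problem is heuristic and assumes a smooth interface with no mushy region [AE, Remark 2.12]. Herbert, Sales and Venkataraman [HSV] found numerically that the motion alone can create mushy regions. They point out that no existence result for strong solutions is known.

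For the one-phase problem in a fixed Euclidean domain, $w=\int_0^tu$ solves an obstacle problem, and the interface is smooth away from a singular set [C1, KN]. Figalli, Ros-Oton and Serra [FRS] proved that the singular times have dimension at most $1/2$ when $n=3$. Colombo [Co] proved that they form a null set when $n=4$, and Long [Lo] recently obtained dimension zero for all $n$.

For (1) the diffusion operator $L(t)$ depends on time in material coordinates. The equation for $w$ then contains the memory term $\int_0^tL'(s)w(s)\,ds$, which is of top order and has no sign, and these results do not apply. Long does allow time-dependent coefficients, but in an obstacle problem without memory, where the temperature equation has the additional source $L'w$. Methods that avoid the obstacle problem [ACS, DFS, KZ] start from a flat or Lipschitz interface. To our knowledge, regularity for general data was open even for the convective Stefan problem on a fixed two-dimensional surface.

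Let $\bar e$ solve $\partial^\bullet\bar e+\bar e\,\nabla_\Omega\cdot\mathbf v=f$ with $\bar e(0)=0$. This is the heat that the source stores in the solid.

**1.1 Assumption.** The source $f$ is smooth, $f\ge\max(0,\nabla_\Omega\cdot\mathbf v)$ and $\bar e<1$. The datum $e_0$ is bounded, exceeds $1$ on an open set $U_0$ with $C^2$ boundary, and vanishes elsewhere.

For $f=0$ the condition on the motion is $\nabla_\Omega\cdot\mathbf v\le0$. This covers inextensible membranes, incompressible convection on a fixed surface, and smooth mean curvature flows. The pointwise form of (1) is
$$
\begin{aligned}
\partial^\bullet u-\Delta_\Omega u+(u+1)\nabla_\Omega\!\cdot\mathbf v&=f&&\text{in }\{u>0\},\\
u=0,\qquad(1-\bar e)V&=|\nabla_\Omega u|&&\text{on }\Gamma=\partial\{u>0\},
\end{aligned}\tag{2}
$$
where $V$ is the outward conormal speed of $\Gamma$ relative to the material.

**1.2 Definition (Classical time).** A time in $(0,T)$ is *classical* if, on an interval around it, $\Gamma$ is a smooth hypersurface transversal to the time slices (or is empty), $u$ is smooth up to $\Gamma$ on the liquid side, and (2) holds.

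The main results are as follows.

**1.3 Theorem (Structure of the interface).** *Under Assumption 1.1, the weak solution has $e=u+1$ where $u>0$ and $e=\bar e$ elsewhere. For $0<t<T$ the interface is the graph, in material coordinates, of a melting time that is locally $C^\alpha$ for all $\alpha<1$. Away from a relatively closed set $\Sigma\subset\Gamma$, the interface is smooth and (2) holds classically. The solid has density zero at every point of $\Sigma$.*

**1.4 Theorem (Size of the set of singular times).** *Under Assumption 1.1, every time in $(0,T)$ is classical except for a relatively closed set of Hausdorff and packing dimension zero.*

**1.5 Theorem (Necessity of the assumptions).**

1. *If $f\ge0$ and $f<\nabla_\Omega\cdot\mathbf v$ somewhere at a time $t_0<T$, then some data of the above form, prescribed at $t_0$, produce a mushy region in the liquid for an interval of times.*
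2. *On the stationary sphere with $f=0$, there are two-phase data with a smooth interface and no mushy region whose interface fails to be a $C^1$ hypersurface for an interval of times.*

Several tools are adapted from the stationary theory. The monotonicity formulae of §3.1 are those of Weiss and Monneau, used as in [FS, FRS]. The frequency gap and the convergence at frequency three are modelled on [Co]. Treating a collision as the meeting of two smooth fronts goes back to [FRS] and to Colombo and Figalli (see the account in [Lo]). Long also compares translates at nearby singular points. The estimates on the memory term and the expansion in Proposition 3.10 appear to be new. We do not claim that the singular times are countable.

Below, $Q_r=B_r\times(-r^2,0]$, and $[\,\cdot\,]_r$ is the averaged $L^{n+3}$ norm on a ball of radius $r$. We write $O_*(r^k)$ for a quantity bounded by $C_\varepsilon r^{k-\varepsilon}$ for every $\varepsilon>0$.

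## 2 Preliminaries

### 2.1 The problem in material coordinates

Pull (1) back to $\Omega(0)$ by the flow. Let $g(t)$ be the resulting metric and $J$ the area Jacobian, and set
$$
\theta=Ju,\qquad E=J(e-\bar e),\qquad \ell=J(1-\bar e),\qquad L\theta=J\Delta_{g(t)}(\theta/J).
$$
Then $E_t=L\theta$, $\ell>0$ and $\ell_t\le0$. In a chart, $L$ is a smooth elliptic operator with principal coefficients $a_{ij}(x,t)$. Primes on $L$ and $a$ denote time derivatives of the coefficients.

The $L^1$ contraction [AE, Theorem 1.4] and the balance of mass show that ordered data and sources give ordered solutions. Hence $e\ge\bar e$ and $\theta=(E-\ell)_+$. For a material set $A$, the function equal to $1$ on $A$ and to $\bar e$ elsewhere solves (1) with a source not exceeding $f$. So the set $\{E\ge\ell\}$ increases with time. In particular $E=\theta+\ell$ wherever
$$w=\int_0^t\theta\,ds$$
is positive. We set $w=0$ for $t<0$. Integration in time gives $Lw-\int_0^tL'w\,ds=E-E(0)$.

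**2.1 Lemma.** *Let $K(t,s)$ be second order operators with smooth coefficients. Suppose $z\in L^\infty(0,T;H^1\cap L^\infty)$ solves $L(t)z(t)-\int_0^tK(t,s)z(s)\,ds=k(t)$ in a ball. Then $z(t)$ obeys the scale-invariant interior $W^{2,p}$ and $C^{2,\alpha}$ estimates, with the norms of $z$ and $k$ on the right replaced by their suprema over $[0,t]$.*

The proof is in the appendix. It follows that $w(t)\in W^{2,p}$ for all finite $p$, and that $E=E(0)$ almost everywhere on $\{w=0\}$. Hopf's lemma gives $w(t)\ge c\operatorname{dist}(\cdot,\partial U_0)$ in $U_0$ for $t>0$. As $w(t)$ is nonnegative and $C^1$, it is positive on $\overline{U_0}$.

We may therefore work locally, away from $\overline{U_0}$ and for $t<T$. With $\chi=\mathbf 1_{\{w>0\}}$,
$$
Lw-w_t=\ell\chi+F,\qquad F=\int_{-\infty}^tL'w\,ds,\qquad 0\le w_t=\theta\le C. \tag{3}
$$
Moreover $\theta_t-L\theta\le C$ everywhere, and $\theta_t-L\theta=-\ell_t\ge0$ in the *liquid* $\{w>0\}$. There $\theta>0$ by the strong maximum principle. We call $\{w=0\}$ the *solid*.

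### 2.2 Some useful results

We use standard linear parabolic theory [Li] and the following facts. The first three concern $\Delta W-W_t=\mathbf 1_{\{W>0\}}$, $W\ge0$. They transfer to constant coefficients by a linear change of variables.

- **(F1)** A solution in $\mathbb R^n\times(-\infty,0]$ with $W(0,0)=0$ and $W\le C(1+|x|^2+|t|)$ is convex in $x$ and nonincreasing in $t$ [CPS, §8].
- **(F2)** A stationary convex global solution with $0$ on its free boundary is either a quadratic form or has a half-space blow-up $\frac12(x\cdot\nu)_+^2$ at $0$ [C2].
- **(F3)** If a solution is close enough to $\frac12(x_n)_+^2$ in $Q_1$, then in $Q_{1/2}$ its free boundary is a smooth graph and the solution is smooth up to it, with universal bounds [CPS, KN].
- **(F4)** Let $D$ be $C^k$ on a unit ball of dimension at most $n$. Its values on $\{|\nabla D|\le\sigma\}$ can be covered by $C_k(1+\|D\|_{C^k}/\sigma)^{n/k}$ intervals of length $\sigma$ [Y].
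- **(F5)** If $0$ is an accumulation point of a semialgebraic set, some real analytic arc starts at $0$ and then lies in the set [Mi, §3].

### 2.3 Preliminary results

**2.2 Lemma.** *If $w(x_0,t)=0$, then $w(t)\le Cr^2$ and $[D^2w(t)]_r\le C$ on $B_r(x_0)$. If $x_0\in\overline{\{w(t)>0\}}$, then $\sup_{B_r(x_0)}w(t)\ge cr^2$.*

*Proof.* For $s\le t$, let $m(s)$ be the supremum of $r^{-2}\sup_{B_r(x_0)}w(s)$ over $r_1\le r\le R$. Lemma 2.1 gives $[D^2w(s)]_r\le C(1+m(s))$ for $r_1\le r\le R/2$, so $[F(s)]_r\le C\int_0^s(1+m)$. Since $w(x_0,s)=0$, the elliptic Harnack inequality yields $m(s)\le C+C\int_0^sm$. Apply Gronwall's inequality and let $r_1\to0$. The constant involves $w$ only through $\sup\theta$ and $R^{-2}\sup_{B_R}w$.

For the second claim, test (3) with a cutoff and move all derivatives onto it. As $w$ increases in time,
$$|\{w(t)>0\}\cap B_\varrho|\le C(\varrho'-\varrho)^{-2}\int_{B_{\varrho'}}w(t)\qquad(\varrho<\varrho').$$
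Let $r^nm_j$ be the liquid volume in the ball of radius $r(\frac12+2^{-j-2})$. If $w\le\eta r^2$ in $B_r$, then $m_0\le C\eta$. By the first claim, $w$ is at most a constant times the squared distance to the solid. Therefore $m_{j+1}\le C4^jm_j^{1+2/n}$ as long as $m_j\le c2^{-jn}$. For small $\eta$ induction gives $m_j\le2^{-jn}m_0$, so $w=0$ in $B_{r/2}$. ∎

**2.3 Lemma.** *Let $w(x_j,t_j)=0$ and $r_j,\delta_j\to0$, and suppose that $B_{r_j/\delta_j}(x_j)$ is solid at time $t_j-\delta_j$. Along a subsequence, $r_j^{-2}w(x_j+r_jx,t_j+r_j^2t)$ and its spatial gradient converge locally uniformly. The limit is a stationary convex solution of the obstacle problem with frozen coefficients, and the rescaled temperatures tend to zero locally uniformly.*

*Proof.* Lemmas 2.1 and 2.2 give compactness and show that the rescaled memory terms tend to zero. The limit is nondecreasing in time. By (F1) it is stationary and convex for $t\le0$, and by uniqueness it remains so afterwards. The temperatures are nonnegative subsolutions, up to a vanishing error, whose averages tend to zero. ∎

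**2.4 Lemma.** *Given $\varepsilon,\eta>0$ there are $\delta,c>0$ with the following property. Suppose that $w(x_0,t)=0$, $r\le R\le\delta^2$, and $B_{R/\delta}(x_0)$ is solid at time $t-\delta$. If $|y-x_0|\le r$ and $w(y,t)\ge\eta r^2$, then*
$$\theta(y,t)\ge c\,(r/R)^{1+\varepsilon}\inf\{\theta(p):\ p\in(x_0,t)+\overline{Q_R},\ w(p)\ge cR^2\}.$$

*Proof.* Rescale to $r=1$ and consider a limit $W$ from Lemma 2.3. By convexity, $W>0$ on a half-space $\{(x-y)\cdot\nu>-\eta/C\}$. For large $\Lambda$, nondegeneracy gives a ball of radius $c\Lambda$ in $B_{\Lambda/8}(y+\Lambda\nu/4)$ on which $W\ge2\eta_0\Lambda^2$, with $\eta_0$ universal. By the Hopf and Harnack inequalities in the half-space, $\theta(y,0)$ is at least $c(\eta)/\Lambda$ times the infimum of $\theta$ on this ball at time $-\Lambda^2/2$.

By compactness the same step is valid for $w$ once $\delta$ is small in terms of $\Lambda$. Repeat it at the scales $\Lambda^kr\le R$, with $\eta_0$ in place of $\eta$, having chosen $\Lambda^{-\varepsilon}\le c(\eta_0)$. ∎

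Define $\tau(x)=\sup\{t\le T:w(x,t)=0\}$ and $w_1=\int_0^tw\,ds$.

**2.5 Lemma.** *Locally, for every $\alpha<1$, we have $\tau\in C^\alpha$ and $w_1(t)\in C^{2,\alpha}$ uniformly in $t$. If $B_r(y)$ meets the solid at time $t$, then $D^2w_1(y,t)$ and $F(y,t)$ are $O_*(r)$, and*
$$
w(y,t)\ge\eta r^2\quad\Longrightarrow\quad\theta(y,t)\ge c_{\varepsilon,\eta}\,r^{1+\varepsilon}. \tag{4}
$$

*Proof.* Fix $x_*$ and suppose $t_*=\liminf_{x\to x_*}\tau(x)<T$. Near $x_*$, and for $t\le t_*+\delta/2$, Lemma 2.4 applies with a fixed $R$. The infimum there is positive by compactness, so (4) holds in this range.

Let $\tau(x)<t_1=\min(\tau(x'),t_*+\delta/2)$ and $r=|x-x'|$. Lemma 2.2 gives $y\in\overline{B_r(x)}$ with $cr^2\le w(y,t)\le Cr^2$ for $\tau(x)<t<t_1$. Integrating (4), we find $t_1-\tau(x)\le Cr^{1-\varepsilon}$. Thus $\min(\tau,t_*+\delta/2)$, and hence $\tau$, is $C^{1-\varepsilon}$ near $x_*$. The solidity hypotheses of Lemmas 2.3 and 2.4 are now automatic at small scales, and (4) follows.

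Integrating (3) in time gives
$$Lw_1-\int_0^t\big(2L'(s)-(t-s)L''(s)\big)w_1\,ds=w+\int_{\min(\tau,t)}^t\ell\,ds.$$
The right side is $C^\alpha$ in $x$, so Lemma 2.1 applies. Finally $F=L'w_1-\int_0^tL''w_1\,ds$, and $w_1$ vanishes on the solid with its spatial derivatives up to order two. ∎

So $\Gamma$ is the graph of $\tau$, and $\theta$ is continuous by Lemma 2.3. The next result is proved in the appendix. Its polynomial dependence on $m$ will be essential.

**2.6 Proposition.** *There is $\eta_1>0$ such that the following holds for small $r$. Suppose that $w$ is within $\eta_1r^2$ of a half-space solution with normal $e_n$ in $B_r\times(-r^2,r^2)$. Suppose also that $\theta\ge m$ on $B_{r/8}(re_n/2)\times\{-r^2\}$, where $0<m<\frac12$. Then $\Gamma$ is a graph $x_n=g(x',t)$ in $B_{r/2}\times(-r^2/4,r^2/4)$. After parabolic rescaling to $r=1$, the $C^k$ norms of $g$ and of $\theta$ in the liquid are at most $m^{-C_k}$, and $-g_t,\ \theta_t\ge m^C$ on $\Gamma$. The constants depend on $w$ only through $\sup\theta$, the bounds of Lemma 2.2 and the $C^{1/2}$ seminorm of $\tau$.*

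*Proof of Theorem 1.3.* Let $\Sigma$ be the set of points of $\Gamma$ with no half-space blow-up. Proposition 2.6 applies near all other points, so $\Sigma$ is relatively closed and (2) holds away from it. By (F2) and a diagonal argument, every blow-up at a point of $\Sigma$ is a nonzero quadratic form. Hence the solid has density zero there. ∎

### 2.4 A weighted energy estimate

For small $|t|$, $t<0$, put $b(t)=|t|^{1/2}\log(1/|t|)$ and define the *windows*
$$\Pi_K=\{|x|<Kb(t)\}.$$
Let $\psi=\zeta\exp\big(-c(|x|-Kb(t))_+^2/|t|\big)$, where $\zeta$ is a decreasing function of $|x|/b(t)$ equal to $1$ on $\Pi_{2K}$ and to $0$ off $\Pi_{3K}$. Then $\psi=1$ on $\Pi_K$ and $\psi_t\le0$. Given $C$, a small choice of $c$ makes $\psi\psi_t+C|\nabla\psi|^2\le C_N|t|^N$ for every $N$.

Suppose that in $\Pi_{3K}$
$$
V_t-LV+\int_{-\infty}^tL'V\,ds=-\mathcal N+G,\qquad \mathcal NV\ge0. \tag{5}
$$
Differences of solutions of (3) have this form. So does a spatial derivative of $w$, with $[G]_r\le C$. In that case $\mathcal N$ is supported on $\Gamma$, where $V=0$, and it drops out on testing with truncations of $V$.

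Set $\mathcal M=\int_{-\infty}^t(|V|+|\nabla V|)\,ds$. Test with $\kappa^2\psi^2V$, where $\kappa$ is a cutoff vanishing initially, and integrate the memory term by parts once. This gives
$$
\begin{aligned}
\sup_t\int\kappa^2\psi^2V^2+\iint\kappa^2\psi^2|\nabla V|^2\le{}& C\iint\psi^2V^2(\kappa^2+|\nabla\kappa|^2+\kappa|\kappa_t|)\\
&+C\iint\kappa^2\psi^2(|GV|+\mathcal M^2)+C_N\iint_{\Pi_{3K}}\kappa^2|t|^NV^2 .
\end{aligned}\tag{6}
$$
We can also take $\kappa=1$ from a time $t_1$ on. Since $\psi_t\le0$, Gronwall's inequality absorbs the memory, and
$$
\sup_{t>t_1}\int\psi^2V^2+\iint_{t>t_1}\psi^2|\nabla V|^2\le C\int_{t=t_1}\psi^2(V^2+\mathcal M^2)+C_N\iint_{\Pi_{3K},\,t>t_1}\big(G^2+|t|^NV^2\big). \tag{7}
$$

## 3 Singular times

Place a point of $\Sigma$ at the origin and normalise so that $a_{ij}(0)=\delta_{ij}$ and $\ell(0)=1$. Its blow-ups have the form $P=\frac12x\cdot Ax$ with $A\ge0$ and $\operatorname{tr}A=1$.

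### 3.1 Monotonicity formulae

Let $\hat w$ be $w$, or $w$ times a smooth function equal to $1$ at the origin. Suppose that
$$
\Delta\hat w-\hat w_t=\chi+G,\qquad [G(t)]_r\le Cr^{\Lambda-2}\ \text{ on }B_r\text{ for }-r^2\le t\le0. \tag{8}
$$
By Lemmas 2.2 and 2.5, this holds for $\hat w=w$ and every $\Lambda<3$.

For any $P$ of the above form, let $v$ be $\hat w-P$ times a fixed spatial cutoff. Put $r=e^{-s}$ and $v_\lambda(y,s)=r^{-\lambda}v(ry,-r^2)$. Norms and inner products in §§3.1–3.2 refer to the Gaussian weight $e^{-|y|^2/4}$, for which $H^1$ embeds compactly in $L^2$. Set
$$\mathcal B_\lambda(\phi,\phi')=2\langle\nabla\phi,\nabla\phi'\rangle-\lambda\langle\phi,\phi'\rangle,\qquad\mathcal W_\lambda=\mathcal B_\lambda(v_\lambda,v_\lambda).$$
With the exponentially small cutoff errors included in $G$,
$$
\langle\partial_sv_\lambda,\phi\rangle=-\mathcal B_\lambda(v_\lambda,\phi)+2r^{2-\lambda}\langle1-\chi-G,\phi\rangle. \tag{9}
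$$
On the solid, $v_\lambda\le0$ and $\partial_sv_\lambda=(\lambda-2)v_\lambda$. Take $\phi=\partial_sv_\lambda$ and $\phi=v_\lambda$. For $2\le\lambda<\Lambda$ we obtain
$$
\partial_s\mathcal W_\lambda\le-\|\partial_sv_\lambda\|^2+Cr^{2(\Lambda-\lambda)},\qquad \partial_s\|v_\lambda\|^2\le-2\mathcal W_\lambda+Cr^{\Lambda-\lambda}\|v_\lambda\|. \tag{10}
$$
Limits of $v_2$ are harmonic quadratic forms, so $\mathcal W_2(\infty)=0$. Hence
$$
\|v_2\|^2+Cr^{\Lambda-2}\ \text{ is nonincreasing in }s,\text{ for every choice of }P. \tag{11}
$$
In particular the blow-up is unique. From now on $P$ denotes it, and the *rank* of the point is the rank of $A$.

### 3.2 Points of rank one

Here $P=\frac12x_n^2$.

**3.1 Lemma.** *If $2\le\lambda\le3$ and $\lambda<\Lambda$, then $\mathcal W_\lambda\ge-Cr^{2(\Lambda-\lambda)}$ and $v_\lambda$ is bounded in $H^1$.*

*Proof.* Let $I=\{\lambda\in[2,\Lambda):\mathcal W_\lambda(\infty)\ge0\}$. By (10), both conclusions hold on $I$, so $I$ is an interval containing $2$. It is relatively closed, because $\mathcal W_\lambda(\infty)$ is a decreasing limit of continuous functions of $\lambda$.

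Suppose that $\lambda=\max I<\min(\Lambda,3)$. For $\mu\in(\lambda,\Lambda)$ we eventually have $\mathcal W_\mu\le-c$. Thus $\|v_\lambda\|\ge c_\varepsilon r^\varepsilon$ and $\mathcal W_\lambda=o(\|v_\lambda\|^2)$. Integrating (10) over unit intervals gives a sequence along which $\|\partial_sv_\lambda\|=o(\|v_\lambda\|)$.

Along a subsequence $v_\lambda/\|v_\lambda\|\to q\neq0$. By (9), $\mathcal B_\lambda(q,\cdot)$ is a nonnegative measure $\nu$ on $\{y_n=0\}$. The trace of $q$ on this plane is nonnegative, since $v=\hat w$ there.

Average the even part of $q$ over $y'$. For $y_n>0$ the result is $\bar q=kH_\lambda(y_n/2)$, where $H_\lambda$ is the Hermite function, and
$$H_\lambda(0)=\frac{2^\lambda\sqrt\pi}{\Gamma(\frac{1-\lambda}2)}<0,\qquad H_\lambda'(0)=\frac{\lambda2^\lambda\sqrt\pi}{\Gamma(1-\frac\lambda2)}\le0 .$$
So $\bar q(0)\ge0$ forces $\bar q'(0+)\ge0$. But $\bar q'(0+)$ is a negative multiple of the mass of $\nu$. Hence $\nu=0$, and $q$ is a Hermite polynomial. This means $\lambda=2$ and $q=y\cdot My-2\operatorname{tr}M$.

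The sign of the trace of $q$ shows that $\operatorname{tr}M\le0$ and that the tangential block of $M$ is nonnegative. By (11), applied to another form $P'$, we have $\langle q,P-P'\rangle\ge0$. This says that $M_{nn}$ is the largest eigenvalue of $M$. Together these facts give $M=0$, a contradiction. ∎

**3.2 Lemma.** *In $Q_r$ we have $w-P=O_*(r^3)$, $\nabla_{x'}w=O_*(r^2)$ and $\theta=O_*(r)$. On the solid, $x_n=O_*(r^2)$.*

*Proof.* Since $v\le0$ on the solid, $(\partial_t-\Delta)|v|\le|G|$. The heat kernel started at time $-4r^2$ and Lemma 3.1 give the first bound. Caccioppoli's inequality then bounds $\nabla v$ in mean square, and $\theta=v_t$ has average $O_*(r)$. The local maximum principle for $|\partial_iw|$, $i<n$, and for $\theta$ gives the next two bounds.

On either half-space, $v$ is supercaloric up to $G$ and is nonnegative on $\{x_n=0\}$. The boundary Lipschitz estimate gives $v\ge-O_*(r^2)|x_n|$, whereas $v=-x_n^2/2$ on the solid. ∎

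The memory term enters at order three, the same order as the thickness of the solid. We now remove it at that order. Change time by $d\tilde t=a_{nn}(0,t)\,dt$ and redefine $w$ accordingly. This preserves (3) and the blow-up, and it makes $a'_{nn}=O(|x|)$.

**3.3 Lemma.** *For a suitable $k\in\mathbb R^n$, the function $\hat w=(1+k\cdot x)w$ satisfies (8) with $\Lambda=3+\gamma$, where $\gamma=1/(2n+6)$.*

*Proof.* We first show that $F=O_*(r^{7/6})$ in $Q_r$. The ball $B_{2r}$ is solid before a time $-O_*(r)$. Fix a later time $t_1\le0$, put $R=r^{2/3}$, and work in $(0,t_1)+Q_R$. There $U=\partial_iw$, $i<n$, satisfies $|U|\le A:=r^{1-\varepsilon}$ by Lemma 3.2.

Let $Y$ solve $Y_t-LY=-\partial_iF+(\partial_iL)w-\chi\partial_i\ell$ with zero parabolic boundary values. Then $|Y|\le B=O_*(R^2)$, and $U-Y$ solves the homogeneous equation in the liquid. For $x_1\in B_{2r}$ we use a comparison function in the style of [C2]:
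$$Z=C_2AR^{-1-\varepsilon}\theta+B\pm(U-Y)-C_1AR^{-2}\big(w-c(|x-x_1|^2+t_1-t)\big).$$
For small $c$, it is a supersolution in the liquid and is nonnegative on $\Gamma$. Consider the parabolic boundary of $(x_1,t_1)+Q_{R/2}$. Where $w\le cR^2/8$, we have $Z\ge0$ if $C_1$ is large. Elsewhere $Z\ge0$ by (4) if $C_2$ is large. Hence
$$|U|\le O_*(r^{1/3})\,\theta+O_*(r^{4/3})\quad\text{at }(x_1,t_1).$$
Integration in $t_1$ gives $\partial_iw_1=O_*(r^{7/3})$ in $B_{2r}$. Interpolation with the $C^{2,\alpha}$ bound gives $\nabla\partial_iw_1=O_*(r^{7/6})$ in $B_r$. In $F=L'w_1-\int L''w_1$, every remaining term is $O_*(r^2)$, because $a'_{nn}=O(r)$. This proves the bound on $F$.

By Lemma 3.2 the solid occupies a fraction $O_*(r)$ of $B_r$. Elliptic estimates at fixed time then give $[D^2(w-P)]_r+r^{-1}[\nabla(w-P)]_r\le Cr^\gamma$. Expanding the coefficients in (3), we find $\Delta w-w_t=(1+l(x))\chi+O(r^{1+\gamma})$ in $[\,\cdot\,]_r$, with $l$ linear. Choose $k$ so that $l(x)+k\cdot x+2k_nx_n=0$. ∎

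**3.4 Proposition.** *For every $K$, the liquid in $\Pi_K$ is divided into two parts, near the vertex, by a continuous graph over $(x',t)$ that lies in the solid.*

*Proof.* We use $\hat w$ from Lemma 3.3.

**The limits of $v_3$.** Let $\mathcal H$ be the space of functions that agree on each half-space $\{\pm y_n>0\}$ with a Hermite polynomial of degree three that is odd in $y_n$. By Lemma 3.1 and (10), $\int^\infty\|\partial_sv_3\|^2<\infty$. So every limit $q$ of $v_3$ has nonnegative trace, and $\mathcal B_3(q,\cdot)$ is a nonnegative measure on the plane.

For $\phi=|y_n|^3-6|y_n|$ we therefore have $\mathcal B_3(q,\phi)=0$. Integration by parts shows that $\mathcal B_3(q,\phi)$ is a positive multiple of the integral of the trace of $q$. So the trace vanishes and $q\in\mathcal H$. Extended homogeneously in $(x,t)$,
$$q=-g^\pm(x',t)\,x_n+c^\pm x_n^3\qquad(\pm x_n>0),$$
where $g^\pm$ are parabolically homogeneous polynomials of degree two, and $g^+\ge g^-$ for $t<0$.

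Near the origin the sets $\{\pm x_n>(|x'|^2+|t|)^{3/4}\}$ are liquid. They are parabolic $C^{1,1/2}$ domains, so Hopf's lemma gives $q_t\ge c|x_n|$. Thus $g^+-g^-\ge c|t|$ for all limits $q$.

**A barrier.** Suppose that $\|v_3-q\|\le\eta$ at time $-4r^2$, where $r^\gamma\le\eta\ll1$. Put $\bar g=(g^++g^-)/2$. We claim that
$$
w(x',\bar g(x',t),t)=0\qquad\text{for }|x'|\le r/2,\quad -r^2/2\le t\le-C\eta^{1/2}r^2. \tag{12}
$$
On the solid in $\{|x|\le r^{9/10}\}$ we have $v-q\le|q|\le r^{7/2}$. So $(v-q-r^{7/2})_+$ is subcaloric there up to $G$, and the heat kernel gives $v\le q+C\eta r^3$ in $Q_r$.

Fix $(x_1',t_1)$ in the stated range. Let $z=x_n-\bar g(x_1',t_1)$ and $d=\frac12(g^+-g^-)(x_1',t_1)$. In the backward parabolic box of size $\varrho=cd/r$ centred at $z=0$, $x'=x_1'$, $t=t_1$, we have
$$w\le\tfrac12z^2-\tfrac34d|z|+C\eta r^3.$$
Since $\ell+F\ge1-Cr$, the function
$$\Psi=\tfrac12(1-C_1r)(|z|-d/4)_+^2+r(|x'-x_1'|^2+t_1-t)$$
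satisfies $L\Psi-\Psi_t\le\ell+F$ when $C_1$ is large. It dominates $w$ on the parabolic boundary once $d^2\ge C\eta r^4$. Hence $w\le\Psi$, which proves (12).

We may always take $\eta=o(1)$ in (12). With Lemma 2.2, this shows that the trace of $v_3$ is $O(r)$ on compact subsets of the plane.

**The rate of convergence.** Let $\phi$ be the part of $v_3$ orthogonal to $\mathcal H$, and put $\delta=\|\partial_sv_3\|+r^\gamma$. As $\mathcal B_3$ vanishes on $\mathcal H$,
$$\mathcal W_3+\mathcal B_3(\phi,\phi)=2\mathcal B_3(v_3,\phi)\le C\delta\|\phi\|+C\delta^2.$$
Here we used (9) and the bound $r^{-1}\langle1-\chi,|\phi|\rangle=O_*(r)$ from Lemma 3.2.

We claim that $\|\phi\|_{H^1}\le C\delta$. Otherwise $\delta=o(\|\phi\|_{H^1})$ along a sequence. Since $\mathcal W_3\ge-C\delta^2$, the display gives $\|\nabla\phi\|\le C\|\phi\|$, so $\phi/\|\phi\|$ has a nonzero limit. This limit has zero trace, and by (9) it solves the eigenvalue equation off the plane. It thus lies in $\mathcal H$ and is orthogonal to $\mathcal H$, which is impossible.

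Consequently $\mathcal W_3\le C\delta^2$. By (10), the nonnegative quantity $X=\mathcal W_3+Cr^{2\gamma}$ satisfies $\partial_sX\le-c\delta^2\le-c'X$. So $v_3$ converges to a single $q$ at a power rate in $r$. Now (12) holds with $\eta$ a power of $r$, and these ranges cover every window near its vertex. ∎

**3.5 Proposition.** *The times of the points of rank one have packing dimension zero.*

*Proof.* Return to the original time variable and fix a chart. The points of rank one form countably many bounded sets $S$ with the following uniformity. Below a fixed scale, every $p\in S$ has $|w-P_p|\le r^{5/2}$ in $p+Q_r$, and the liquid in $p+\Pi_5$ splits as in Proposition 3.4.

Let $w_p^\pm$ be the restrictions of $w$ to the two parts. Each solves (3), since a vertical segment in the liquid stays in one part. Each is within $Cr^{5/2}$ of a half-space solution in $p+Q_r$.

**Continuing the fronts separately.** Fix $p=0\in S$ and a small $r$, and let $B$ be the section of $\Pi_4$ at $t_1=-r^2$. Restart (1) at $t_1$, keeping $E$ on the upper liquid in $B$ and setting $E=0$ elsewhere. Integrating the new temperature $\tilde\theta$ continues $w^+_p$ from $t\le t_1$ to a solution $\tilde w^+$ of (3) in $B$.

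By comparison $\tilde\theta\le\theta=o(1)$. So $\tilde w^+$ is within $o(r^2)$ of a half-space solution for $|x|\le2r$, $|t|\le r^2$. By (4) and comparison with the linear equation, $\tilde\theta\ge c_\eta r^{3/2}$ on the part of this cylinder where $x_n\ge\eta r$. The proofs of Lemmas 2.2–2.5, run from scale $r$ downwards, therefore give uniform growth bounds and a uniform $C^{1/2}$ bound for the melting time of $\tilde w^+$.

Proposition 2.6 now yields a smooth front $\tilde g^+$. In the same way we obtain $\tilde g^-$. Their $C^k$ norms are at most $r^{-C_k}$, and $\partial_t(\tilde g^+-\tilde g^-)\le-r^C$. Let $t=D(x')$ be the time at which they cross.

**Locating nearby singular points.** Let $p'=(x',x_n,t')\in S$ with $|p'|\le r^3$. The splittings at $p$ and $p'$ agree in $p'+\Pi_3$ at time $t_1$. Indeed, the liquid on which they disagree carries a solution of (3) of size $o(r^2)$, and this vanishes by Lemma 2.2.

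Apply (7), centred at $p'$, to $V=w^\pm_{p'}-\tilde w^\pm$. Here $G=0$, and $V$ vanishes up to time $t_1$. So $V$ is smaller than every power of $r$ in $p'+\Pi_1$.

Put $\delta=r^N$. At time $t'-\delta^2$, on the ball of radius $\delta$ around $p'$, the functions $\tilde w^\pm$ are within $C\delta^{5/2}$ of the two halves of $P_{p'}$. By nondegeneracy both fronts lie within $C\delta^{5/4}$ of the same hyperplane in the half-sized ball. Hence, for large $N$,
$$|\tilde g^+-\tilde g^-|+|\nabla_{x'}(\tilde g^+-\tilde g^-)|\le C\delta^{1/4}\quad\text{at }(x',t').$$
So $D$ is defined on a ball of radius $r^C$ around $x'$, with $C^k$ norm at most $r^{-C_k}$. With $\sigma=\delta^{1/5}$, we have $|D(x')-t'|+|\nabla D(x')|\le\sigma$.

Cover $S$ by $r^{-C}$ balls and apply (F4). The times of $S$ are covered by $r^{-C_k}\sigma^{-n/k}$ intervals of length $\sigma$, where $C_k$ does not depend on $N$. Their upper box dimension is at most $n/k+5C_k/N$. Let $N\to\infty$ and then $k\to\infty$. ∎

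### 3.3 Points of higher rank

Let $P$ have rank at least two. For $h=(x_h,t_h)\in\Gamma$ near $0$, put $w^h=w(h+\cdot)$ and $\theta^h=\theta(h+\cdot)$. Then $w^h$ solves (3) with translated coefficients.

Fix small $\eta_2,r_0>0$ with $|w-P|\le\eta_2r^2/2$ in $Q_r$ for $r\le r_0$. Call $\rho>0$ *admissible* for $h$ if
$$|w^h-P|\le\eta_2r^2\ \text{ in }Q_r\qquad\text{for all }\rho\le r\le r_0.$$
Let $\rho(h)$ be the infimum of the admissible scales. It tends to $0$ with $h$.

If $\rho$ is admissible and $h,r,\rho/r\to0$, the rescalings of $w^h$ at scale $r$ subconverge to quadratic forms of rank at least two, by (F2) and the smallness of $\eta_2$. The rescaled solid then collapses into a subspace of codimension two.

**3.6 Lemma.** *Fix $\varepsilon,\eta>0$. If $h$ is small and $r$ is admissible, then $\theta^h\ge cr^\varepsilon$ on $Q_r\cap\{w^h\ge\eta r^2\}$, and $w^h=0$ in $B_r$ for $t\le-Cr^{2-\varepsilon}$.*

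*Proof.* Take $\eta$ small and let $m(r)$ be the infimum in question. Compare $\theta^h$ with the solution of the linear equation that vanishes on a thin tube around the limiting subspace and starts from $m(r)$ times the indicator of a liquid ball. A subspace of codimension two has zero capacity, so the tube has no effect in the limit.

Thus for every large $\Lambda$ we have $m(r/\Lambda)\ge cm(r)$, with $c$ independent of $\Lambda$, once $h$, $r$ and $\rho(h)/r$ are small. Iteration gives the first claim. Lemma 2.4 covers the scales comparable to $\rho(h)$.

Suppose that a point of $B_r$ melts at time $-R^2$, with $R>2r$. By Lemmas 2.2 and 2.4, some point of $B_{2r}$ has $\theta^h\ge c(r/R)^{1+\varepsilon}R^\varepsilon$ throughout $(-R^2,0)$. Since $w^h\le Cr^2$ there, $R\le Cr^{1-\varepsilon}$. ∎

Given a window and a bottom scale $\rho$, define for $r\ge\rho$
$$\|V\|_r^2=r^{-n-2}\iint_{Q_r\cap\{t<-\rho^2\}}\psi^2(V^2+r^2|\nabla V|^2).$$

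**3.7 Lemma.** *Let $V_j$ solve (5) for $t<-\rho_j^2$, with coefficients translated by $h_j\to0$. Let $\omega_j(r)=A_jr^\alpha+B_jr^\beta$, where $0<\beta<\alpha<2$. Assume the following for $\rho_j\le r\le r_0$.*

1. *$V_j=0$ in $B_r$ before time $-O_*(r^2)$. If $r\to0$ and $r/\rho_j\to\infty$, the rescaled supports of $\mathcal N_j$ collapse, along a subsequence, into finitely many subspaces of codimension two.*
2. *The root mean square of $G_j$ on $Q_r$ is at most $Cr^{-2}\omega_j(r)$, and $|V_j|\le CA_j|t|^{-C}$.*
3. *$\|V_j\|_{r_0}\le C\omega_j(r_0)$ and $\|V_j\|_r\le C(r/\rho_j)^2\omega_j(r)$.*

*If $\beta>1$, then $\|V_j\|_r\le C\omega_j(r)$ uniformly. If $\beta<1<\alpha$ and this bound fails, then along a subsequence there are $r_j\to0$ and $M_j\to\infty$ such that $B_jr_j^\beta\le CA_jr_j^\alpha$ and $V_j(r_jx,r_j^2t)/(M_j\omega_j(r_j))$ converges in $L^2_{\rm loc}(\{t<0\})$ to a nonzero linear function of $x$.*

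*Proof.* Suppose that $M_j=\max_r\|V_j\|_r/\omega_j(r)\to\infty$, with the maximum attained at $r_j$. By the third assumption, $r_j\to0$ and $r_j/\rho_j\to\infty$.

The memory on $Q_{Rr_j}$ only involves $Q_{r_j^{1-\varepsilon}}$. Since $\psi_t\le0$, its contribution to $\|V_j\|_{Rr_j}$ in (6) is at most
$$r_j^{2-C\varepsilon}\|V_j\|_{r_j^{1-\varepsilon}}=o(M_j\omega_j(r_j)).$$
The terms containing $G_j$ and $|t|^N$ are negligible by the second assumption.

So the normalised functions are bounded in the energy norms of (6), and their weighted $L^2$ norms on $Q_2$ stay away from zero. They converge strongly in $L^2$ away from the subspaces and from $t=0$. The energy bounds exclude concentration near these sets. The limit is therefore nonzero. It is locally in $L^2H^1$ and caloric off sets of zero capacity, so it is caloric for $t<0$.

Its root mean square on $Q_R$ is at most $C(aR^\alpha+(1-a)R^\beta)$ for all $R>0$, where $a=\lim A_jr_j^\alpha/\omega_j(r_j)$. By Liouville's theorem it is affine, and letting $R\to0$ shows that it is linear. This is impossible if $\beta>1$. If $\beta<1$, it forces $a>0$. ∎

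**3.8 Lemma.** *Fix a small $\varepsilon>0$. For small $h\in\Gamma$ and admissible $\rho$,*
$$
\|w^h-w\|_r\le C\big(|h|r^{2-\varepsilon}+\rho^{1-\varepsilon}r^{1+\varepsilon}\big)\qquad(\rho\le r\le r_0). \tag{13}
$$
*Given $N$, if $h$ is small and $\rho(h)\ge|h|^N$, then $w^h$ satisfies the flatness hypothesis of Proposition 2.6 at a scale in $[c\rho(h),\rho(h)]$. In particular $|h|^N$ is admissible for all small $h\in\Sigma$.*

*Proof.* The function $V=w^h-w$ solves (5) with $[G]_r\le C|h|$. Also $|V|+\|V\|_{r_0}\le C|h|$ and $\|V\|_r\le Cr^2$. Lemmas 3.6 and 3.7 give (13).

Take $\varepsilon<1/N$, and let $W$ be a limit of $w^h$ at scale $\rho(h)\ge|h|^N$. Minimality of $\rho(h)$ gives $W\ne P$. By (13), $W-P$ grows at most like $|x|^{1+\varepsilon}$ in mean square. So $W$ is not a quadratic form, and (F2) gives the flatness. ∎

**3.9 Lemma.** *Fix $K$ and a small $\gamma>0$. If $h\in\Gamma\cap\Pi_K$ is small and $R=|t_h|^{1/2}$, then $\rho(h)\ge R^{1+4\gamma}$.*

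*Proof.* Suppose that $R^{1+4\gamma}$ is admissible along a sequence $h\to0$. We use the weight belonging to $\Pi_{2K}$. Write
$$
w(x+x_h,t)-w(x,t)=(w^h-w)(x,t)+\int_t^{t+R^2}\theta^h(x,s)\,ds. \tag{14}
$$
On $B_R\times(-R^2,-R^2/2)$, the root mean square of (14) is at least $c_\varepsilon R^{2+\varepsilon}$, by (13) and Lemma 3.6. Since $|x_h|$ and $|\nabla w|$ are $O_*(R)$ here, it follows that $|x_h|\ge R^{1+\gamma}$.

Let $U$ be the derivative of $w$ in the direction of $x_h$. Then $\|U\|_r\le Cr$. Lemma 3.7 applies to $U$, with bottom scale $R^2$ and
$$\omega(r)=r^{1+\gamma}+R^\gamma r^{1-\gamma/2}.$$
The bound $\|U\|_r\le C\omega(r)$ would make (14) of size $O_*(R^{2+\gamma/2})$, so it fails. There are thus scales $r\ge cR^{2/3}$ and numbers $M\to\infty$ for which $U/(Mr^{1+\gamma})$ has a nonzero rescaled limit.

The quotient of (14) by $|x_h|$ is an average of translates of $U$ by $o(r)$, so it has the same limit. By (13), however, its size is at most
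$$C\big(r^{2-\varepsilon}+R^{2\gamma}r+R^{1-\gamma}\big)\le Cr^{1+\gamma}.$$
This is a contradiction. ∎

For $h\in\Gamma\cap\Pi_K$ we also have $\rho(h)\le C(|x_h|+R)$. By Lemmas 3.6, 3.8 and 3.9, Proposition 2.6 thus applies at $h$ on a scale $R^{1+o(1)}$, with $m=R^{o(1)}$.

We record this in coordinates that follow the front. Put
$$\Phi(x,\sigma)=w(x,\tau(x)+\sigma),\qquad\sigma\ge0,\qquad r=|\tau(x)+\sigma|^{1/2}.$$
Say that a function of $(x,\sigma)$ belongs to $\mathcal S^k$ if each derivative $\partial_x^\alpha\partial_\sigma^i$ of it is $O_*(r^{k-|\alpha|-2i})$ near the vertex of every window. Lemma 3.6 gives $r^2\le|\tau(x)|\le O_*(r^2)$ there. Proposition 2.6 and interior estimates for $\theta$ now yield
$$
\tau,\Phi\in\mathcal S^2,\qquad\partial_\sigma^2\Phi(x,0)\ge c_\varepsilon r^{-2+\varepsilon},\qquad\Phi\ge c_\varepsilon r^{2+\varepsilon}\min(\sigma/r^2,1)^2. \tag{15}
$$
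The last bound also uses that $\Phi$ increases in $\sigma$.

**3.10 Proposition.** *For every $N$, all sufficiently small $h\in\Sigma$ satisfy $|t_h|\le|h|^N$.*

*Proof.* Suppose that a sequence $h=h_j\to0$ in $\Sigma$ violates this. Fix an even integer $d>2N$.

**An expansion adapted to the sequence.** Consider the polynomials in $h$ of degree at most $d$ that vanish at $0$. After passing to a subsequence, they have a basis $\pi_1,\pi_2,\dots$ with $\pi_{i+1}(h_j)=o(\pi_i(h_j))$. To construct it, take a limit of the normalised evaluations at $h_j$, choose $\pi_1$ outside its kernel, and repeat in the kernel. We may assume that $|\pi_i(h_j)|\ge|h_j|^{d/2}$ exactly for $i\le m_*$.

Taylor expansion gives
$$
\tau(x+x_h)-t_h=\tau+\sum_i\pi_i(h)\tau_i+\dots,\qquad\Phi(x+x_h,\sigma)=\Phi+\sum_i\pi_i(h)\Phi_i+\dots, \tag{16}
$$
where $\tau_i,\Phi_i\in\mathcal S^{2-d}$ and $\Phi_i=\partial_\sigma\Phi_i=0$ at $\sigma=0$. For $r\ge|h|^{1/4}$, the remainders and their derivatives are $O(|h|^{d+1}r^{-C})$. We prove by induction that
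$$
\tau_m,\Phi_m\in\mathcal S^2\qquad(m\le m_*). \tag{17}
$$

**An approximate solution.** Assume (17) for all $i<m$. Let $\tilde\tau,\tilde\Phi$ be the sums in (16) truncated to $i<m$. Set $\tilde w=\tilde\Phi(x,t-\tilde\tau(x))$ for $t>\tilde\tau(x)$, and $\tilde w=0$ elsewhere.

Take $\rho=|h|^{2d}$, which is admissible by Lemma 3.8. For $r\ge\rho$, the number $|h|$ is at most a fixed positive power of $r$. So (15) shows that, in any window, $\tilde w>0$ exactly where $t>\tilde\tau$, that $\tilde\tau-\tau=o(|t|)$, and that $|\tilde w-w|+r|\nabla(\tilde w-w)|\le Cr^2$.

The function $\tilde w$ solves the translated equation (3) with a residual $G$ supported in its liquid. Express $G$ in the variables $(x,\sigma)$. It is a smooth function of $h$ that vanishes at $h=0$, and by the induction hypothesis its $h$-derivatives are $O_*(1)$. Therefore
$$G=\sum_i\pi_i(h)G_i+|h|^{d+1}O_*(1),\qquad G_i=O_*(1).$$
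At a fixed $(x,\sigma)$, the pair $(\tilde\tau,\tilde\Phi)$ differs from the exact pair in (16) by $O(\pi_m(h_j))$, together with its derivatives. So $G=O(\pi_m(h_j))$ there, which forces $G_i=0$ for $i<m$. Hence $G=\pi_m(h_j)O_*(1)$ at all scales $r\ge\rho$.

**The induction step.** The difference $V=w^h-\tilde w$ solves (5). We have $|V|\le C|\pi_m(h)||t|^{-C}$. This follows from (16) when $r\ge|h|^{1/4}$, and from $|\pi_m(h)|\ge|h|^{d/2}$ otherwise. After decreasing $r_0$, (7) gives $\|V\|_{r_0}\le C|\pi_m(h)|$. Lemma 3.7 therefore yields
$$\|V\|_r\le C\big(|\pi_m(h)|r^{2-\varepsilon}+\rho^{1/2}r^{3/2}\big).$$
Divide by $\pi_m(h_j)$ and let $j\to\infty$, noting that $\rho^{1/2}=o(\pi_m(h_j))$. We find that
$$V_m=\Phi_m-\tau_m\partial_\sigma\Phi$$
has root mean square $O_*(r^2)$ on the liquid part of $Q_r\cap\Pi_K$, for every $K$. We also know that $V_m\in\mathcal S^{2-d}$. This loss of $d$ powers does not depend on the number of derivatives. Interpolation on boxes of sides $r^{1+\varepsilon}$ and $r^{2+\varepsilon}$ thus gives $V_m\in\mathcal S^2$.

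At $\sigma=0$ we have $\partial_\sigma V_m=-\tau_m\partial_\sigma^2\Phi$. By (15), $\tau_m\in\mathcal S^2$, and then $\Phi_m\in\mathcal S^2$. This proves (17).

**The contradiction.** The points $h_j$ lie in the semialgebraic set
$$\{h:\ |t_h|>|h|^N,\ |\pi_i(h)|\le|h|^{d/2}\text{ for }i>m_*\}.$$
By (F5), this set contains an analytic arc $h(\lambda)=(\xi(\lambda),t(\lambda))$ issuing from $0$. If the arc vanishes to order $k$, then $t(\lambda)$ vanishes to order at most $kN$. Put $\pi_0=1$ and $\tau_0=\tau$. For fixed $x$,
$$\tau(x+\xi(\lambda))-t(\lambda)=\sum_{i=0}^{m_*}\pi_i(h(\lambda))\,\tau_i(x)+O(\lambda^{kd/2}).$$
Apply $\partial_\lambda-\xi'(\lambda)\cdot\nabla_x$, which annihilates the first term on the left. Each Taylor coefficient of $t(\lambda)$ of order below $kd/2$ is then a fixed linear combination of the $\tau_i(x)$ and $\nabla\tau_i(x)$ with $i\le m_*$.

By (17), all these quantities tend to zero as $(x,\tau(x))\to0$ in $\Pi_1$. Hence $t(\lambda)=O(\lambda^{kd/2})$, contrary to $d>2N$. ∎

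*Proof of Theorem 1.4.* The nonclassical times are the times of $\Sigma$. They form a relatively closed set because the surface is compact. Proposition 3.5 treats rank one.

Fix $N$. By Proposition 3.10, the remaining points form countably many bounded sets on which $|t-t'|\le|x-x'|^N$. The times of each such set have upper box dimension at most $n/N$. Packing dimension is countably stable and bounds Hausdorff dimension, so letting $N\to\infty$ finishes the proof. ∎

### 3.4 Necessity of the assumptions

*Proof of Theorem 1.5.* For the first part, take a small ball $B$ on whose closure $f<\nabla_\Omega\cdot\mathbf v$ at time $t_0$. For a short time, the solution with datum $\mathbf 1_B$ has $u=0$ and solves $\partial^\bullet e+e\nabla_\Omega\cdot\mathbf v=f$. On a closed interval of times after $t_0$, its values on the transported ball stay in a compact subset of $(\frac12,1)$. Now take the datum $(1+\varepsilon)\mathbf 1_B$ with $\varepsilon$ small. By the $L^1$ contraction, $\frac12<e<1$ on a part of that ball of positive measure throughout the interval.

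For the second part, let $H$ be the open upper hemisphere. Let $U_\varepsilon\subset H$ be a geodesic ball of fixed small radius at distance $\varepsilon$ from the equator, with nearest equatorial point $z$. Put $e_0=2\cdot\mathbf 1_{U_\varepsilon}$ in $H$, and extend it so that $e_0-\frac12$ is odd under reflection. The initial interface consists of three disjoint spheres.

By uniqueness, the solution is the corresponding extension of the one-phase solution in $H$ with zero boundary temperature. Its potential solves the obstacle problem $\Delta w_\varepsilon-\partial_tw_\varepsilon=\mathbf 1_{\{w_\varepsilon>0\}}-e_0$. As $\varepsilon\to0$, it converges in $C^1(\overline H)$, uniformly in time, to the potential for a tangent ball. By Hopf's lemma that potential has positive inward normal derivative at $z$ for $t>0$.

Fix small times $0<t_1<t_2$, and then a small $\varepsilon$. For $t\in[t_1,t_2]$ the upper side of the equator is liquid near $z$. It is solid near $-z$ by nondegeneracy. By symmetry the whole equator belongs to the interface. If the interface were a $C^1$ hypersurface, the equator would be one of its components. A connected collar above it would then consist of a single phase, which is false. ∎

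## A Proofs

*Proof of Lemma 2.1.* Rescale space to the unit ball and let $\zeta$ be a cutoff. For large $\mu$, the Dirichlet inverse of $L(t)-\mu$ turns the equation for $\zeta z$ into a Volterra equation with kernel $(L(t)-\mu)^{-1}K(t,s)$. This kernel is bounded on $H^1_0$, on $W^{1,p}_0$, and on the subspaces of $W^{2,p}$ and $C^{2,\alpha}$ with zero boundary values. The Neumann series therefore converges in each of these spaces, and uniqueness in $H_0^1$ identifies its sum with $\zeta z$. The commutators with $\zeta$ are of first order. Shrinking the cutoff gives, in turn, the $W^{1,p}$, $W^{2,p}$ and $C^{2,\alpha}$ estimates. ∎

*Proof of Proposition 2.6.*

**The $C^{1,\alpha}$ bound.** Fix a point of $\Gamma$ in the inner part of the cylinder. Let $\varrho^2\beta(\varrho)$ be the uniform distance from $w$ to the half-space solutions in the backward cylinder of radius $\varrho$ at that point. Freezing the coefficients in (3) leaves an error $O(\varrho^{1/2})$ in $[\,\cdot\,]_\varrho$. So $w$ is within $C\varrho^{5/2}$ of the solution $W$ of the frozen obstacle problem with the same boundary values.

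If $\beta(\varrho)$ is small, (F3) applies to $W$. By nondegeneracy, its free boundary passes within $C\varrho^{5/4}$ of our point. Hence
$$\beta(\lambda\varrho)\le C\big(\lambda+\varrho^{1/4}\lambda^{-1}+\varrho^{1/2}\lambda^{-2}\big)\qquad(0<\lambda<1/4).$$
A fixed small $\lambda$ shows that flatness persists at all smaller scales. Taking $\lambda\ge\varrho^{1/8}$ then gives $\beta(\varrho)\le C(\varrho/r)^{1/9}$.

After rescaling, $\Gamma$ is thus a parabolic $C^{1,1/9}$ graph with uniform bounds. Boundary Schauder estimates and Hopf's lemma show that $\nabla\theta$ is Hölder continuous up to $\Gamma$, and that $\partial_n\theta\ge cm$ there.

**Higher derivatives.** In a neighbourhood of size $m^C$, write the level sets of $\sigma=\theta/\ell$ as $x_n=X(x',\sigma,t)$. With $\mu=d\sigma+\delta_0$, the equation and the Stefan condition combine into
$$\mu\,X_t=\operatorname{div}_{x',\sigma}\big(\mathbf A\,\mathbf 1_{\sigma>0}\big)+\mathbf B\,\mathbf 1_{\sigma>0}.$$
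This follows by integrating the weak equation in $x_n$ below a level set. Here $\mathbf A$ and $\mathbf B$ are smooth functions of $(x',\sigma,t,X,\nabla X)$. For $L=\Delta$ and $\ell=1$,
$$\mathbf A=\big(\nabla_{x'}X,\ -(1+|\nabla_{x'}X|^2)/X_\sigma\big).$$
In general, the symmetric part of $\mathbf A_p=\partial\mathbf A/\partial(\nabla X)$ is the matrix $a/\ell$ in the new coordinates, so it is positive definite.

The gradient $\nabla X$ is $C^\alpha$ in $(x',t)$ for some $\alpha\le\frac14$. Suppose that $X$ and $\nabla X$ are locally $H^s$ in $(x',t)$, with values in $L^2(d\sigma)$. This holds for small $s>0$. Let $\Delta_j$ be the Littlewood–Paley projections in $(x',t)$, and put $Y_j=\Delta_j(\zeta X)$ for a cutoff $\zeta$. In the following bounds we suppress square-summable factors in $j$.

We have
$$\mu\,\partial_tY_j=\operatorname{div}\Delta_j(\zeta\mathbf A\mathbf 1_{\sigma>0})+\mu R_j,\qquad\|R_j\|_{L^2(\mu)}\le C2^{-js}.$$
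We first obtain $\|Y_j\|_{L^2(\mu)}\le C2^{-j(s+1/2)}$. Where the spatial frequency is comparable to $2^j$, this is the trace inequality. Where the time frequency is comparable to $2^j$, it follows by testing with the Hilbert transform in time.

Bony's paralinearisation theorem [Bo] and the commutator estimate for $C^\alpha$ coefficients give $\Delta_j(\zeta\mathbf A)=\mathbf A_p\nabla Y_j+O(2^{-j(s+\alpha)})$ in $L^2$. Testing with $Y_j$ now yields $\|\nabla Y_j\|_{L^2}\le C2^{-j(s+\alpha)}$.

Thus $s$ improves to $s+\alpha$. Iteration bounds all tangential derivatives, and the equation bounds the remaining ones. Each $C^k$ bound takes finitely many steps, each with constants polynomial in $1/m$. The lower bounds for $-g_t$ and $\theta_t$ follow from the Stefan condition. ∎
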